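\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Def}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[subsection]{Remark}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\A{\mathcal A}
\newcommand\E{\mathcal E}
\newcommand\calH{\mathcal H}
\newcommand\R{\mathcal R}
\newcommand\calS{\mathcal S}
\newcommand\sfH{\mathsf H}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\End}{End}

\begin{document}
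\title[$L^2$ torsion of pseudomanifolds]{A Cheeger--M\"uller theorem for the $L^2$ torsion of Riemannian pseudomanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the analytic and the combinatorial $L^2$ torsions of a flat Hilbertian bundle over a compact Riemannian pseudomanifold, which may have boundary, corners and singular strata of any depth. There is no determinant class, acyclicity, Witt or parity hypothesis. We prove that the ratio of the two torsions is local, and that it depends on the bundle only through its dimension and its determinant line bundle. For unitary bundles this holds for every bounded measurable metric. For arbitrary bundles it holds for every piecewise smooth metric, and an example shows that some regularity is then necessary.
\end{abstract}
\maketitle

\section{Introduction}

Ray and Singer \cite{RS} conjectured that their analytic torsion of a closed manifold equals the Reidemeister torsion. This was proved by Cheeger \cite{Ch79} and M\"uller \cite{Mu78}. It was extended to unimodular bundles by M\"uller \cite{Mu93}, to all flat bundles of finite rank by Bismut and Zhang \cite{BZ}, and to manifolds with boundary by L\"uck \cite{Lu} and Br\"uning and Ma \cite{BM}, among others.

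For unitary bundles of modules over a finite von Neumann algebra, the equality was obtained by Burghelea, Friedlander, Kappeler and McDonald \cite{BFKM} under the determinant class condition. Braverman, Carey, Farber and Mathai \cite{BCFM} dispensed with this condition by placing both torsions in the determinant line of the extended cohomology. Their theorem concerns unimodular bundles on closed manifolds of odd dimension. It rests on the computation of the relative torsion of closed manifolds in \cite{BFK01}. Zhang \cite{Zh} proved the full Bismut--Zhang formula in this language for coverings of closed manifolds. In the presence of a boundary, the closest results are those of \cite{BFK99}, for unitary bundles and product metrics, and of Wa{\ss}ermann \cite{Wa}, for coverings of odd dimensional manifolds and bundles which are unimodular along the boundary. Both assume determinant class.

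For pseudomanifolds the comparison is a problem of long standing even in finite rank; see Dar \cite{Dar}, Lesch \cite[Problem 5.1]{Le98} and the introduction of \cite{MV}. It has been carried out for isolated conical singularities \cite{Lud,HS} and for certain wedge singularities of depth one \cite{ARS,HV}. We know of no earlier result in arbitrary depth.

The purpose of this paper is to treat all compact pseudomanifolds $X$ and all flat Hilbertian bundles $\E$ over them. In this generality a heat trace expansion is not available. We therefore use the analytic torsion $\rho_t$ obtained by omitting the times less than $t$ from the heat integral. When $\log\rho_t$ has the usual expansion, its constant term gives the $\zeta$-regularized torsion. Let $\R_t(X,\E)$ be the logarithm of the ratio of $\rho_t$ to the combinatorial torsion of a triangulation $K$. We prove (Theorem \ref{T:local}) that it is determined by the stars of the simplices:
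\begin{equation}\label{E:intro1}
 \R_t(X,\E)=\sum_{\sigma\in K}(-1)^{\dim\sigma}\R_t(\St\sigma,\E)+O(t^\infty).
\end{equation}
The main result (Theorem \ref{T:main}) is the formula
\begin{equation}\label{E:intro2}
 \R_t(X,\E)=\R_t(X,\det\E)+(\dim\E-1)\,\R_t(X,\CC)+O(t^\alpha)
\end{equation}
for every $\alpha<1/2$. Here $\det\E$ is an ordinary flat line bundle, whose holonomy is the Fuglede--Kadison determinant of the holonomy of $\E$. The formula holds for all $\E$ if the metrics are piecewise smooth, and for all bounded measurable Riemannian metrics if $\E$ is unitary. It is false without any such hypothesis (Proposition \ref{P:sharp}).

In particular, for two unimodular bundles of the same dimension the quotient of the analytic torsions converges as $t\to0$, and the limit is the quotient of the combinatorial torsions. On a smooth manifold with boundary, \eqref{E:intro2} carries the formulas of \cite{BZ,BM} over from line bundles to all Hilbertian bundles. The theorem of \cite{BCFM} is a special case, and \cite{BFK01} is not used. On a singular space the scalar term $\R_t(X,\CC)$ is localized by \eqref{E:intro1}, but we do not evaluate it in closed form; here \cite{Lud,HS,ARS,HV} say more in the cases which they treat.

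To prove \eqref{E:intro1} we subdivide $K$ to mesh $\sqrt t$. After rescaling, the cone of the map from cochains to forms has a spectral gap independent of $t$, and this makes its torsion local. The torsion of such a cone was introduced in \cite{CMM,BFK01}. Fine triangulations and Whitney forms were used by Dodziuk and Patodi \cite{DP} and by M\"uller \cite{Mu78}, who showed in this way that on a closed manifold the ratio of the torsions does not depend on the orthogonal representation. Formula \eqref{E:intro1} is related to the gluing formula of Lesch \cite{Le13}, which cuts along a smooth hypersurface. We also use Weil's double complex, Cheeger's Poincar\'e lemma for cones \cite{Ch80}, and finite propagation speed as in \cite{CGT}. The passage from \eqref{E:intro1} to \eqref{E:intro2} adapts the counting of indices in Gilkey's proof of the local Gauss--Bonnet theorem \cite{Gi}.

\tableofcontents

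\section{Torsion of a Hilbert complex}\label{S:torsion}

In this section we define the truncated torsion and express it through a mapping cone.

Throughout, $\A$ is a finite von Neumann algebra with a finite, normal, faithful trace $\tau$. Hilbert spaces are Hilbert $\A$-modules and operators are $\A$-linear; for ordinary vector bundles $\A=\CC$. We write $\Tr$, $\dim$, $\Det$ for the von Neumann trace, the von Neumann dimension and the Fuglede--Kadison determinant. Complexes have finite length, $N$ is multiplication by $q$ in degree $q$, and $\Str T=\Tr((-1)^NT)$.

\subsection{Finite complexes}\label{SS:finite}
A complex $C$ is \emph{finite} if its modules are finitely generated and its differential is bounded. We recall the following from \cite[\S\S3--7]{BCFM}. The extended cohomology of $C$ has an oriented determinant line $\det\calH(C)$, which contains a positive element $\rho(C)$, the torsion. A homotopy equivalence $\phi$ induces, functorially, an isomorphism $\phi_*$ of these lines, depending only on its homotopy class. The torsion is multiplicative in direct sums, and an isomorphism $u:C\to C'$ satisfies
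\begin{equation}\label{E:iso}
 u_*\rho(C)=\prod_q\Det(u_q^*u_q)^{(-1)^q/2}\,\rho(C').
\end{equation}
If $C$ is contractible, then $\rho(C)$ is the number $\exp(-\frac12\Str(N\log\Delta))$, where $\Delta$ is the Laplacian.\footnote{This is the sign forced by \eqref{E:iso}, and the one used for the analytic torsion in \cite{BCFM}. The formula for a finite acyclic complex is printed there with the opposite sign.}

For a chain map $\phi:(C,\partial)\to(C',\partial')$ we put $\Cone(\phi)^q=C'^q\oplus C^{q+1}$, with differential $(x,y)\mapsto(\partial'x+\phi y,-\partial y)$.

\begin{Lem}\label{L:split}
(a) If $i:C'\to Z$ is the inclusion of a closed subcomplex of a finite complex, and the quotient $C''$ is contractible, then $\rho(Z)=\rho(C'')\,i_*\rho(C')$.

(b) If $\phi:C\to C'$ is a homotopy equivalence of finite complexes, then $\rho(C')=\rho(\Cone\phi)\,\phi_*\rho(C)$.
\end{Lem}

\begin{proof}
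(a) Write $Z=C'\oplus C''$ orthogonally. Let $b:C''\to C'$ be the off-diagonal part of the differential and let $\kappa$ be a contraction of $C''$. Then $\left(\begin{smallmatrix}1&b\kappa\\0&1\end{smallmatrix}\right)$ is an isomorphism from the direct sum complex to $Z$, of determinant one in each degree.

(b) Let $Z$ be the cone of $(\phi,-1):C\to C'\oplus C$. Its subcomplexes $C$ and $C'$ have quotients $\Cone(\phi)$ and $\Cone(-1)$, and the latter has torsion $1$. The inclusion of $C$ is homotopic to $\phi$ followed by the inclusion of $C'$. Apply (a) twice.
\end{proof}

\subsection{Admissible complexes}\label{SS:adm}
Let $(H,d)$ be a Hilbert complex, so that $d$ is closed and densely defined. Put $D=d+d^*$ and $\Delta=D^2$. For $a>0$ let $H_{\le a}$ and $H_{>a}$ be the spectral subcomplexes of $\Delta$. We call $H$ \emph{admissible} if each $H_{\le a}$ is finite and $\dim H_{\le a}$ grows at most polynomially in $a$.

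Chain maps and homotopies always refer to $\dom d$ with its graph norm. Since $d^*\Delta^{-1}$ contracts $H_{>a}$, the inclusion of $H_{\le a}$ is a homotopy equivalence. Hence the line $\det\calH(H)=\det\calH(H_{\le a})$ and the Euler characteristic $\chi=\sum(-1)^q\dim H^q_{\le a}$ are independent of $a$, and do not change when the scalar product is replaced by an equivalent one.

For $0<\theta\le1$ the function $T\mapsto\Tr|T|^\theta$ is subadditive, and $\Tr|bTb'|^\theta\le\|b\|^\theta\|b'\|^\theta\Tr|T|^\theta$; see \cite{FK}. We shall pass from norm estimates to trace estimates by means of
\begin{equation}\label{E:interp}
 \Tr|T|\le\|T\|^{1-\theta}\,\Tr|T|^\theta .
\end{equation}
Let $b$ be bounded and self-adjoint. The spectral subspace of $D+b$ for $[-x,x]$ embeds, by projection, in that of $D$ for $[-x-\|b\|,x+\|b\|]$. So the cone of a map from a finite complex to an admissible one is admissible. Also, by Duhamel's formula and the Fourier transform,
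\begin{equation}\label{E:duh}
 \|F(D+b)-F(D)\|\le C_F\|b\|
\end{equation}
for every Schwartz function $F$.

Put $E_1(x)=\int_x^\infty e^{-u}\,du/u$. The function $e_t(\lambda)=E_1(t\lambda)+\log\lambda$ is entire, and $e_t(0)=-\gamma-\log t$, where $\gamma$ is Euler's constant.

\begin{Def}
The torsion of an admissible complex $H$, truncated at time $t>0$, is the element of $\det\calH(H)$ given by
\[
 \rho_t(H)=\rho(H_{\le a})\exp\Big(\tfrac12\Str_{H_{\le a}}\big(Ne_t(\Delta)\big)+\tfrac12\Str_{H_{>a}}\big(NE_1(t\Delta)\big)\Big).
\]
\end{Def}

By the formula for contractible complexes, this is independent of $a$. Let $H'$ be obtained from $H$ by multiplying the scalar product in degree $q$ by $t^{q-n/2}$. Its Laplacian is $t\Delta$, and \eqref{E:iso} together with $e_1(t\lambda)=e_t(\lambda)+\log t$ gives
\begin{equation}\label{E:scale}
 \rho_1(H')=t^{n\chi/4}\rho_t(H).
\end{equation}

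\subsection{Relation with the $\zeta$-function}\label{SS:zeta}
Suppose that, for some positive element $\rho^{\rm an}\in\det\calH(H)$ and some $0<\alpha<1$,
\begin{equation}\label{E:expansion}
 \log\frac{\rho_t(H)}{\rho^{\rm an}}=\sum_{j=1}^nc_jt^{-j/2}+c_0(\log t+\gamma)+O(t^\alpha),\qquad t\to0 .
\end{equation}
For large $\Re s$ the function $\zeta(s)=\Str_{H_{>a}}(N\Delta^{-s})$ equals
\[
 \frac{s}{\Gamma(s)}\int_0^\infty t^{s-1}\Str_{H_{>a}}\big(NE_1(t\Delta)\big)\,dt .
\]
We have $s/\Gamma(s)=s^2(1+\gamma s+\cdots)$, and $e_t=-\gamma-\log t+O(t)$ on $[0,a]$. It follows that $\zeta$ is meromorphic for $\Re s>-\alpha$ and regular at $0$, and that $\rho^{\rm an}=\rho(H_{\le a})\,e^{\zeta'(0)/2}$. This is the analytic torsion of \cite{BCFM}. The expansion \eqref{E:expansion} holds, in particular, if $\Str(Ne^{-t\Delta})\sim\sum_{j\ge0}a_jt^{(j-n)/2}$.

\begin{Lem}\label{L:var}
Let $H$ be admissible, with $\Delta$ invertible. Let $u_s$ be a smooth path of bounded invertible operators of degree zero, and put $d_s=u_sdu_s^{-1}$, $v_s=\dot u_su_s^{-1}$. Then
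\[
 \frac{d}{ds}\log\rho_t(H,d_s)=-\Re\Str(v_se^{-t\Delta_s}).
\]
\end{Lem}

\begin{proof}
The orthogonal projection $Q_s$ onto $\ker d_s=u_s\ker d$ is smooth in $s$. The partial inverse of $d_s$ is
\begin{equation}\label{E:S}
 S_s=(1-Q_s)\,u_s\,d^*\Delta^{-1}u_s^{-1}Q_s .
\end{equation}
It is smooth in $s$ both in the operator norm and in a Schatten norm of large finite order, and $\Delta_s^{-1}=S_s^*S_s+S_sS_s^*$. Put $w(x)=E_1(t/x)$. This function vanishes to infinite order at $0$, and $xw'(x)=e^{-t/x}$. The Laplacians on exact elements of degree $q$ and on coexact elements of degree $q-1$ are unitarily equivalent, so $\log\rho_t=\frac12\Str w(S^*S)$.

Differentiating \eqref{E:S} gives $(1-Q)\dot SQ=(1-Q)(vS-Sv)Q$. Since $S$ is odd, the derivative of $\log\rho_t$ equals
\begin{multline*}
 \Re\Str\big(w'(S^*S)S^*(vS-Sv)\big)\\
 =-\Re\Str\big(v\,[\,w'(SS^*)SS^*+w'(S^*S)S^*S\,]\big)=-\Re\Str(ve^{-t\Delta}).\qedhere
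\end{multline*}
\end{proof}

\begin{Prop}\label{P:cone}
Let $\phi:C\to H$ be a homotopy equivalence from a finite complex to an admissible one. Let $\Delta_s$ be the Laplacian of $\Cone(s\phi)$ and let $P$ be the projection onto the summand $C$. Then
\begin{multline}\label{E:cone}
 \log\frac{\rho_t(H)}{\phi_*\rho(C)}=\tfrac12\Str\big(NE_1(t\Delta_1)\big)-\tfrac12\Str\big(NPe_t(\Delta_0)\big)\\
 -\int_0^1\Str\big(P(e^{-t\Delta_s}-e^{-t\Delta_0})\big)\frac{ds}s ,
\end{multline}
where all supertraces are taken in the cone.
\end{Prop}

\begin{proof}
We first show that
\begin{multline}\label{E:limit}
 \lim_{s\to0}\big(\log\rho_t(\Cone(s\phi))+\chi\log s\big)\\
 =\log\frac{\rho_t(H)}{\phi_*\rho(C)}+\tfrac12\Str\big(NPe_t(\Delta_0)\big).
\end{multline}
If $H$ is finite, this follows from Lemma \ref{L:split}(b), the identity $(s\phi)_*=s^\chi\phi_*$, and the continuity of $e_t(\Delta_s)$ at $s=0$. If $\phi$ takes values in $H_{\le a}$, then $H_{>a}$ splits off the cone orthogonally, so \eqref{E:limit} holds again.

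In general let $\phi_0$ be the projection of $\phi$ to $H_{\le a}$. Then $\phi-\phi_0=d\kappa+\kappa\partial$ with $\kappa=d^*\Delta^{-1}(\phi-\phi_0)$. The cones of $s\phi_0$ and $s\phi$ are conjugate by $\left(\begin{smallmatrix}1&-s\kappa\\0&1\end{smallmatrix}\right)$. By Lemma \ref{L:var}, the logarithms of their truncated torsions differ by $O(s)$. This proves \eqref{E:limit}.

Now $\Cone(s\phi)$ is the conjugate of $\Cone(\phi)$ by $1\oplus s^{-1}$, and $\Str(Pe^{-t\Delta_0})=-\chi$. By Lemma \ref{L:var}, the derivative of the expression under the limit in \eqref{E:limit} is the integrand in \eqref{E:cone}. Integrate over $(0,1]$.
\end{proof}

\begin{Cor}\label{C:anomaly}
Let $G_s$, $0\le s\le1$, be a smooth path of positive invertible operators of degree zero. Suppose that $H$ is admissible for the scalar products $\langle G_s\cdot,\cdot\rangle$, uniformly in $s$. Then
\[
 \log\frac{\rho_t(H,G_1)}{\rho_t(H,G_0)}=-\frac12\int_0^1\Str\big(G_s^{-1}\dot G_se^{-t\Delta_{G_s}}\big)\,ds .
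\]
\end{Cor}

\begin{proof}
Choose $\phi$ as above. For $\eps>0$, Lemma \ref{L:var} with $u_s=G_s^{1/2}\oplus1$ gives this formula for $\Cone(\eps\phi)$ and the operators $G_s\oplus1$. Let $\eps\to0$, using \eqref{E:limit} on the left and \eqref{E:interp}, \eqref{E:duh} on the right.
\end{proof}

\section{Estimates for functions of the Laplacian}

The two lemmas of this section take the place of a heat kernel construction. Neither requires any regularity of the coefficients.

\begin{Lem}\label{L:prop}
Let $D,D'$ be self-adjoint operators on two Hilbert modules having a common closed submodule. Let $\psi_0,\dots,\psi_l$ be commuting operators on this submodule, extended by zero, with $0\le\psi_j\le1$ and $\psi_0^2=\psi_0$. Assume that for $1\le j\le l$ the operator $\psi_j$ preserves $\dom D$ and
\[
 \psi_j\psi_{j-1}=\psi_{j-1},\qquad[D,\psi_j]\psi_{j-1}=0,\qquad\|[D,\psi_j]\|\le\eta .
\]
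Assume also that $D'\psi_l=D\psi_l$ on $\dom D$. Then for every Schwartz function $F$ and every bounded operator $b=\psi_0b\psi_0$,
\[
 |\Tr bF(D)-\Tr bF(D')|\le C_{F,l}\,\|b\|\,\eta^{l/2}\big(\Tr|F(D)|^{1/2}+\Tr|F(D')|^{1/2}\big).
\]
\end{Lem}

\begin{proof}
Duhamel's formula gives
\[
 (1-\psi_j)e^{iuD}\psi_0=i\int_0^ue^{i(u-w)D}[D,\psi_j](1-\psi_{j-1})e^{iwD}\psi_0\,dw .
\]
By induction, the norm of this operator is at most $(\eta|u|)^j$. The difference $e^{iuD'}\psi_0-\psi_le^{iuD}\psi_0$ is given by the same integral with $j=l$ and with $D'$ in the first exponential. Hence $\|\psi_0(e^{iuD'}-e^{iuD})\psi_0\|\le(\eta|u|)^l$. Integrate against the Fourier transform of $F$ and apply \eqref{E:interp} with $\theta=1/2$.
\end{proof}

In the applications $D$ and $D'$ coincide near a set $Z$, the operator $\psi_0$ is the characteristic function of $Z$, and the other $\psi_j$ are nested Lipschitz cut-off functions. For a de Rham complex, $[D,\psi]=d\psi\wedge{}-(d\psi\wedge{})^*$ whatever the metrics are.

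\begin{Lem}\label{L:smooth}
Let $\Delta_G$ be the Laplacian of a Hilbert complex for the scalar product $\langle G\cdot,\cdot\rangle$. The map $G\mapsto e^{-\Delta_G}$ is smooth for the norm topologies. Each of its derivatives is bounded in terms of $\|G\|$ and $\|G^{-1}\|$ alone.
\end{Lem}

\begin{proof}
Put $T_1=G^{-1}d^*Gd$ and $T_2=dG^{-1}d^*G$. These operators are self-adjoint for the new scalar product and have orthogonal supports. Therefore $e^{-\Delta_G}=e^{-T_1}+e^{-T_2}-1$. The vector $x=(T_1-z)^{-1}y$ is determined by
\[
 \langle Gdx,dx'\rangle-z\langle Gx,x'\rangle=\langle Gy,x'\rangle,\qquad x'\in\dom d .
\]
Let $z$ lie on the rays $-1+(1\pm i)\RR_+$. The form on the left is linear in $G$. It is bounded, and coercive in absolute value, for the norm $(\|dx\|^2+|z|\|x\|^2)^{1/2}$, uniformly in $z$. By the Lax--Milgram lemma and the Neumann series, the resolvent is smooth in $G$ and its derivatives are $O(|z|^{-1})$. Cauchy's formula proves the assertion for $e^{-T_1}$. The operator $GT_2G^{-1}$ has the same form as $T_1$, with $(d^*,G^{-1})$ in place of $(d,G)$.
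\end{proof}

\section{Combinatorial $L^2$ torsion of a pseudomanifold}\label{S:comb}

In this section we construct a finite model of the complex of $L^2$ forms, with estimates which survive subdivision.

\subsection{Riemannian pseudomanifolds}
A \emph{pseudomanifold} $X$ of dimension $n\ge1$ is the space of a finite simplicial complex $K$ which is a union of $n$-simplices, and in which each $(n-1)$-simplex is a face of at most two of them. Its regular part consists of the open $n$-simplices and of the open $(n-1)$-simplices which are faces of exactly two. Compact manifolds with boundary or corners are examples. We write $b_\sigma$ for the barycenter of $\sigma$ and $\lambda_v$ for the barycentric coordinate of a vertex $v$. The star $\St\sigma$ is the union of the closed $n$-simplices containing $\sigma$. It is a pseudomanifold, and it is a cone with apex at any interior point of $\sigma$.

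Let $g_K$ be the metric making all simplices equilateral with edges of length one. A \emph{Riemannian metric} on $X$ is a measurable field $g$ of scalar products with $C^{-1}g_K\le g\le Cg_K$ for some $C$. It is \emph{piecewise smooth} if it is given by smooth metrics on the closed simplices, compatible with restriction to faces. A function is piecewise smooth if it is continuous, and smooth on each closed simplex.

Let $\E\to X$ be a flat bundle whose fiber is a finitely generated Hilbertian $\A$-module $M$, and put $\dim\E=\dim M$. Let $h$ be a Hermitian metric on $\E$, that is, a norm continuous family of admissible scalar products on the fibers. We consider the Hilbert complex of $L^2$ forms on the regular part with values in $\E$, with the maximal extension of $d$. On a smooth manifold this means absolute boundary conditions. The domain of $d$ is denoted by $W(X,\E)$, and by $W(X)$ for scalar forms. It is invariant under bi-Lipschitz maps. It is not changed by subdivision, since polyhedra of codimension two have zero capacity.

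\subsection{The double complex}\label{SS:cech}
Let $\check C(K,\E)=\bigoplus_\sigma W(\St\sigma,\E)[-\dim\sigma]$, with differential $\delta+(-1)^{\dim\sigma}d$, where $\delta$ is the \v Cech coboundary. Restriction to the stars of the vertices is a chain map $\operatorname{res}:W(X,\E)\to\check C(K,\E)$.

Let $v\notin\sigma$. Multiplication by $\lambda_v$, followed by extension by zero, maps $W(\St(\sigma\cup v),\E)$ boundedly to $W(\St\sigma,\E)$, as one sees by approximating $\lambda_v$ by $(\lambda_v-\eps)_+$. The same holds for $d\lambda_v\wedge{}=[d,\lambda_v]$, and also for $\sigma=\emptyset$, $\St\emptyset=X$. So $(\kappa\omega)_\sigma=\sum_v\lambda_v\omega_{v\sigma}$ is a bounded operator on the double complex augmented by $W(X,\E)$, and $\delta\kappa+\kappa\delta=1$. The anticommutator of $\kappa$ with the total differential is $1+T$, where $T$ lowers the \v Cech degree and is therefore nilpotent. Thus $\kappa(1+T)^{-1}$ is a contraction, and $\operatorname{res}$ is a homotopy equivalence.

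Let $w_\sigma$ be the Whitney form of $\sigma$. By the same boundedness statement,
\[
 c(\omega)=\sum_\sigma w_\sigma\wedge\omega_\sigma
\]
defines a chain map $\check C(K,\E)\to W(X,\E)$. Since $c\circ\operatorname{res}=1$, it is a homotopy inverse of $\operatorname{res}$.

The next lemma is due to Cheeger \cite{Ch80}. We include a proof because boundaries are allowed here.

\begin{Lem}\label{L:poincare}
The cohomology of $W(X)$ is finite dimensional. If $X$ is a cone, restriction to a smaller concentric cone is an isomorphism on cohomology.
\end{Lem}

\begin{proof}
This is clear for $n=1$. By \ref{SS:cech} and induction, it suffices to treat a cone over a pseudomanifold $L$ of dimension $n-1$ for which the first assertion is known. We may use the metric $dr^2+r^2g_L$, $0<r<1$.

The differential of $L$ has closed range, so $1-\Pi=d_L\kappa+\kappa d_L$, where $\Pi$ is the harmonic projection and $\kappa$ is bounded on $L^2$. Apply $\Pi$ and $\kappa$ for each $r$, letting $\kappa$ anticommute with $dr$. Both are bounded on the cone, since lowering the degree along $L$ gains a factor $r$. Smoothing in $r$ shows that $1-\Pi=d\kappa+\kappa d$ on $W(X)$.

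We are left with one copy of the maximal operator $d/dr$ on $L^2((0,1),r^adr)$, $a=n-1-2q$, for each element of a basis of the harmonic $q$-forms on $L$. This operator is onto, because $\int_0^r$ is Hilbert--Schmidt for $a<1$ and $\int_1^r$ is Hilbert--Schmidt for $a>-1$. Its kernel consists of the constants if $a>-1$ and is zero otherwise. Both assertions follow.
\end{proof}

\subsection{The finite model}\label{SS:model}
Let $\sfH_\sigma$ be the space of scalar $g_K$-harmonic forms on $\St\sigma$, with the $L^2$ scalar product divided by the volume of the star. Let $\E_\sigma$ be the module of parallel sections over $\St\sigma$, with the scalar product $h(b_\sigma)$. Then $W(\St\sigma,\E)=W(\St\sigma)\otimes\E_\sigma$. Put
\[
 C(K,\E)=\bigoplus_\sigma(\sfH_\sigma\otimes\E_\sigma)[-\dim\sigma].
\]
By Lemma \ref{L:poincare}, scalar Hodge theory on each star provides an inclusion $i:C(K,\E)\to\check C(K,\E)$, a projection $p$, and a homotopy $k$ from $ip$ to $1$ for the differential $(-1)^{\dim\sigma}d$. They satisfy $pi=1$ and $k^2=0$, $ki=0$, $pk=0$. Set
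\[
 i'=(1+k\delta)^{-1}i,\quad p'=p(1+\delta k)^{-1},\quad k'=(1+k\delta)^{-1}k,\quad\partial=p\delta i'.
\]
The inverses are finite sums, as $\delta$ raises $\dim\sigma$. The perturbation lemma \cite{Cr} states that $\partial^2=0$, that $i'$ and $p'$ are chain maps with $p'i'=1$, and that $k'$ is a homotopy from $i'p'$ to $1$. We obtain a homotopy equivalence
\[
 \phi_K=c\,i':(C(K,\E),\partial)\longrightarrow W(X,\E).
\]
The maps $\partial$ and $\phi_K$ do not depend on $g$ or $h$. On the summand of $\sigma$ they depend only on $\St\sigma$. Moreover, $\partial$ sends this summand to those of the simplices containing $\sigma$, and $\phi_K$ sends it to forms supported in $\St\sigma$.

\begin{Prop}\label{P:gap}
Suppose that each vertex of $K$ lies in at most $\Lambda$ simplices, that $\Lambda^{-1}g_K\le g\le\Lambda g_K$, and that $\Lambda^{-1}h(b_\sigma)\le h\le\Lambda h(b_\sigma)$ on each star $\St\sigma$. Then $\|\partial\|$ and $\|\phi_K\|$ are bounded above, and the Laplacian of $\Cone(\phi_K)$ is bounded below, by positive constants depending only on $n$ and $\Lambda$.
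\end{Prop}

\begin{proof}
The stars have finitely many combinatorial types and bounded overlap. Hence all the maps and homotopies in \ref{SS:cech} and \ref{SS:model} are bounded in terms of $n$ and $\Lambda$ for the graph norms. They yield a contraction $\kappa$ of the cone with such a bound. If $x$ is orthogonal to the cocycles of the cone, then $\|x\|\le\|\kappa dx\|\le C\|dx\|$, because $x-\kappa dx$ is a cocycle. As the cone is exact, its Laplacian is at least $C^{-2}$.
\end{proof}

\subsection{Fine subdivisions}\label{SS:fine}
Order the vertices of $K$, and let $K_m$ be its $m$-th edgewise subdivision \cite{EG}. Each $n$-simplex is cut into $m^n$ simplices, which are translates of finitely many fixed simplices scaled by $1/m$. For $0<t\le1$ and $m=\lceil t^{-1/2}\rceil$, the data $(K_m,g/t,h)$ satisfy the hypotheses of Proposition \ref{P:gap} with $\Lambda$ independent of $t$.

Let $2a_0$ be the resulting lower bound, and let $H$ be the complex of $L^2$ forms for $(g,h)$. The operator $D$ of the cone sends $(x,0)$ to $(Dx,\phi_{K_m}^*x)$, so $\phi_{K_m}^*$ is injective on $H_{\le a_0/t}$. By polar decomposition this module embeds in $C(K_m,\E)$. Thus $H$ is admissible, and
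\begin{equation}\label{E:weyl}
 \dim H_{\le a}\le C(1+a)^{n/2}.
\end{equation}
The constant is uniform when $g$ and $h$ vary within fixed factors. We denote the determinant line of $H$ by $\det\calH(X,\E)$.

\begin{Def}
The truncated analytic torsion $\rho_t(X,\E)\in\det\calH(X,\E)$ is $\rho_t(H)$. The combinatorial torsion is $\rho_K(X,\E)=(\phi_K)_*\rho(C(K,\E))$.
\end{Def}

\begin{Rem}\label{R:comb}
1. If $X$ is a PL manifold, with or without boundary, its stars are balls and $\sfH_\sigma=\CC$. Then $C(K,\E)$ is the simplicial cochain complex, and $\phi_K$ is the Whitney map, which inverts the de Rham isomorphism. So $\rho_K$ is the usual combinatorial torsion. For unimodular $h$ it is that of \cite{BCFM}.

2. In general $\rho_K$ is a form of the intersection torsion proposed in \cite{Dar}. The construction of \ref{SS:model} applies to any system of complexes with finite dimensional cohomology indexed by the simplices. A quasi-isomorphism $f$ of systems gives an isomorphism $p'fi'$ of the finite models, which is triangular with the maps induced on local cohomology along the diagonal. When $X$ has no boundary, the system $W(\St\sigma)$ may therefore be replaced by intersection cochains of middle perversity \cite{Ch80,GM}. This interpretation is not needed in the proofs. Other scalar products on the spaces $\sfH_\sigma$ would multiply $\rho_K$ by $c^{\dim\E}$ with $c$ independent of $\E$, which does not affect \eqref{E:intro2}.
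\end{Rem}

\begin{Lem}\label{L:subdiv}
Let $K'$ be a subdivision of $K$. Then $\log(\rho_{K'}/\rho_K)=\sum_{\sigma\in K}\ell_\sigma$, where $\ell_\sigma$ depends only on the restrictions to $\St\sigma$ of $K'$, $\E$, $h$ and the ordering of the vertices.
\end{Lem}

\begin{proof}
The carrier of $\sigma'\in K'$ is the smallest simplex of $K$ containing it. Send each vertex of $K'$ to the first vertex of its carrier. This simplicial map defines a refinement map $A:\check C(K,\E)\to\check C(K',\E)$ which commutes with $\operatorname{res}$. Hence $B=p'Ai':C(K,\E)\to C(K',\E)$ satisfies $\phi_{K'}B\simeq\phi_K$. By Lemma \ref{L:split}(b), $\rho_{K'}/\rho_K=\rho(\Cone B)$.

Filter all complexes by the dimension of the carrier. The maps $A,i',p',k'$ preserve the filtrations. The graded map of $B$ is a direct sum of maps $B_\sigma$, each depending only on the data on $\St\sigma$. By Lemma \ref{L:split}(a) it remains to show that every $\Cone(B_\sigma)$ is contractible. As a complex it is the tensor product of $\E_\sigma$ with a finite dimensional complex. So it suffices to show, for scalar coefficients, that the corresponding graded piece of $A$ is a quasi-isomorphism.

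This piece is the composition
\begin{multline*}
 W(\St\sigma)[-\dim\sigma]\longrightarrow C^*(K'|_\sigma,K'|_{\partial\sigma})\otimes W(\St\sigma)\\
 \longrightarrow\bigoplus_{\sigma'}W(\St\sigma')[-\dim\sigma'],
\end{multline*}
where $\sigma'$ runs over the simplices with carrier $\sigma$. The first arrow is a quasi-isomorphism since the simplicial map has degree one on $(\sigma,\partial\sigma)$. The second is given by restrictions. Both $\St\sigma$ and $\St\sigma'$ are cones with apex $b_{\sigma'}$, and each contains a concentric copy of the other. By Lemma \ref{L:poincare} the restrictions are quasi-isomorphisms.
\end{proof}

\section{Locality of the relative torsion}\label{S:local}

In this section $g$ is any Riemannian metric and $h$ is any Hermitian metric. We define the \emph{relative torsion}
\[
 \R_t(X,\E)=\log\frac{\rho_t(X,\E)}{\rho_K(X,\E)}\in\RR .
\]
Stars are given the restricted triangulation, bundle and metrics.

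\begin{Thm}\label{T:local}
As $t\to0$,
\[
 \R_t(X,\E)=\sum_{\sigma\in K}(-1)^{\dim\sigma}\R_t(\St\sigma,\E)+O(t^\infty).
\]
\end{Thm}

\begin{proof}
For a set $I$ of vertices of $K$, let $X_I$ be the union of the $n$-simplices containing $I$. Thus $X_\emptyset=X$, and $X_I$ is empty if $I\ne\emptyset$ is not a simplex. For a quantity $Q$ defined for these spaces put $\calS Q=\sum_I(-1)^{|I|}Q(X_I)$. We have to prove that $\calS\R_t=O(t^\infty)$.

\emph{Step 1.} Suppose that $Q(Y)$ is a sum over the simplices $\xi\subset Y$ of $K$ of terms depending only on $\xi$ and its star in $Y$. Then $\calS Q=0$. Indeed, given $\xi$, choose a vertex $v$ of $\xi$. The stars of $\xi$ in $X_I$ and $X_{I\cup v}$ coincide, so the terms cancel in pairs.

This applies to the Euler characteristic, computed from $C(K,\E)$. By Lemma \ref{L:subdiv} it also applies to $\log(\rho_{K_m}/\rho_K)$. In view of \eqref{E:scale}, the number $\calS\R_t$ is unchanged if we replace $(K,g,t)$ by $(K_m,g/t,1)$, where $m=\lceil t^{-1/2}\rceil$. We make this replacement, but continue to write $\lambda_v$ for the barycentric coordinates of $K$. They now have Lipschitz constants $O(1/m)$.

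\emph{Step 2.} For each $X_I$ and $0\le s\le1$, let $D_s$ be the operator $D$ of $\Cone(s\phi_{K_m})$. By \ref{SS:adm} and \eqref{E:weyl},
\begin{equation}\label{E:vol}
 \Tr|F(D_s)|^{1/2}\le C_Fm^n
\end{equation}
for each Schwartz function $F$. We claim that, if $b$ is one of $N$, $P$, $NP$, then
\begin{equation}\label{E:cancel}
 \calS\Str\big(bF(D_s)\big)=O(m^{-\infty})\qquad\text{uniformly in }s.
\end{equation}
Let functions on $X$ act on forms by multiplication, and on $C(K_m,\E)$ through their values at the barycenters. Partition $X$ into Borel sets $Z_v\subset\{\lambda_v\ge1/(n+1)\}$, and split the supertrace accordingly.

Fix $v$. The spaces $X_I$ and $X_{I\cup v}$ coincide over $\{\lambda_v>0\}$. By the locality of $\partial$ and $\phi_{K_m}$ noted in \ref{SS:model}, their operators $D_s$ coincide, for large $m$, on elements supported in $\{\lambda_v\ge1/(2n+2)\}$. If $\psi$ is a fixed smooth function of $\lambda_v$, then $\|[D_s,\psi]\|=O(1/m)$. For the de Rham part this is clear. The other parts are sums of uniformly bounded blocks with bounded overlap, each supported in a star of $K_m$, where $\psi$ varies by $O(1/m)$.

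Thus Lemma \ref{L:prop} applies with $\psi_0=1_{Z_v}$, with $\eta=O(1/m)$, and with any $l$. By \eqref{E:vol}, the contributions of $Z_v$ for $I$ and $I\cup v$ cancel up to $O(m^{-\infty})$. This proves \eqref{E:cancel}.

\emph{Step 3.} Apply $\calS$ to \eqref{E:cone} at time $1$. By Proposition \ref{P:gap}, $D_1^2$ is bounded below and $PD_0^2$ is bounded above, independently of $m$. So the functions $E_1(x^2)$ and $e_1(x^2)$ in the first two terms may be replaced by fixed Schwartz functions, and \eqref{E:cancel} applies.

The quantity $\calS\Str(P(e^{-D_s^2}-e^{-D_0^2}))$ is $O(m^{-\infty})$ by \eqref{E:cancel}. It is also $O(m^ns^{1/2})$ by \eqref{E:interp}, \eqref{E:duh} and \eqref{E:vol}. Hence it is $s^{1/4}O(m^{-\infty})$, and its integral against $ds/s$ is $O(m^{-\infty})$.
\end{proof}

\section{Dependence on the Hermitian metric}\label{S:herm}

Over a star the bundle is trivial, and $h$ can be deformed to a parallel metric. In this section we compute the supertrace which controls this deformation.

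\subsection{The regularity condition}
We shall assume the following.
\begin{enumerate}
\item[(R)] The metric $h$ is piecewise smooth. Each point of $X$ has a neighborhood on which either $h$ is parallel or $g$ agrees with a piecewise smooth metric.
\end{enumerate}
Besides piecewise smooth metrics, this allows, for example, any isolated conical singularities near which $h$ is parallel.

\begin{Prop}\label{P:index}
Assume (R), and let $\E=X\times M$ be trivial as a flat bundle. Let $\Delta_h$ be its Laplacian and let $\Delta$ be the Laplacian on scalar forms. For every piecewise smooth $f:X\to\End M$ and every $\alpha<1/2$,
\[
 \Str(fe^{-t\Delta_h})=\Str\big((\Tr_Mf)\,e^{-t\Delta}\big)+O(t^\alpha).
\]
The estimate is uniform in compact smooth families of pairs $(h,f)$ which satisfy (R) with the same neighborhoods.
\end{Prop}

\begin{proof}
If $h$ is constant, then $\Delta_h=\Delta\otimes1$ and the two sides are equal. By Lemma \ref{L:prop} for the metric $g/t$, and by \eqref{E:weyl}, changing the metrics away from the support of $f$ changes both sides by $O(t^\infty)$. Using a partition of unity, we may therefore assume that $g$ is piecewise smooth.

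For a bounded function $\beta$ put
\[
 \mu(\beta)=\Str\big(\beta f(e^{-t\Delta_h}-e^{-t\Delta}\otimes1)\big).
\]
We have to estimate $\mu(1)$. Put $\eps=\sqrt t$. By \eqref{E:weyl}, $|\mu(\beta)|\le C\eps^{-n}\sup|\beta|$. Fix a small $\theta>0$ and set $r_k=\eps^{1-(n+1-k)\theta}$ for $0\le k\le n$, so that $r_k/r_{k-1}=\eps^\theta$.

\emph{Step 1: a partition of unity.} Let $\sigma$ be a $k$-simplex. Near its interior we use coordinates $(u,y)\in\sigma\times\Gamma$. Here $u$ is given by $k$ of the barycentric coordinates of the vertices of $\sigma$, and $y=(y_a)$ consists of those of the vertices of its link. The set $\Gamma$ is the infinite cone over the link. Put $|y|=\sum y_a$.

Choose a smooth function $\psi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Order the simplices by increasing dimension, and put
\[
 \psi_\sigma=\psi\Big(r_k^{-1}\sum_{v\notin\sigma}\lambda_v\Big),\qquad\eta_\sigma=\psi_\sigma\prod_{\xi\text{ before }\sigma}(1-\psi_\xi).
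\]
Then $\sum\eta_\sigma=1$. For small $\eps$, on the support of $\eta_\sigma$ we have $|y|\le2r_k$ and $\lambda_v\ge r_{k-1}/2$ for all $v\in\sigma$, where $r_{-1}=1$. The other functions $\psi_\xi$ with $\dim\xi=k$ vanish there. So the derivatives of $\eta_\sigma$ of order $j$ in $u$ are $O(r_{k-1}^{-j})$.

Make a substitution $(u,y)\mapsto(u+\sum y_av_a(u),y)$ after which every $\partial/\partial y_a$ is orthogonal to $\sigma$ along $\sigma$. The vector field $v_a$ is determined by the metric of the simplex $\sigma\cup a$, so the substitution is the same for all simplices containing it. The bounds on the derivatives of $\eta_\sigma$ are preserved.

Write $r=r_k$. Let $b(|x|)$ be a smooth radial function supported in the unit ball of $\RR^k$, with integral one and with vanishing moments of orders $1,\dots,l-1$. For $p\in\sigma$ put
\[
 \beta_p(u,y)=b\big(\operatorname{dist}_\sigma(p,u)/r\big)\,\eta_\sigma(p,y).
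\]
Taylor's formula in normal coordinates centered at $u$ gives
\[
 \eta_\sigma=r^{-k}\int_\sigma\beta_p\,d\!\operatorname{vol}(p)+O(\eps^{l\theta})
\]
uniformly. For $k=0$ we simply have $\beta_p=\eta_\sigma$. Put $L=4r/\eps$. We shall prove that, uniformly in $p$,
\begin{equation}\label{E:bump}
 \mu(\beta_p)=O(\omega),\qquad\omega=r^{(k+1)(1-\theta)}L^n .
\end{equation}
For large $l$ this gives $\mu(\eta_\sigma)=O(r^{1-(k+1)\theta}L^n)=O(\eps^{1-C_n\theta})$. As $\theta$ is arbitrary, the proposition follows.

\emph{Step 2: a symmetric model.} Let $\beta_p\ne0$. Take normal coordinates $x$ on $\sigma$ centered at $p$. On each $n$-simplex containing $\sigma$,
\begin{equation}\label{E:normal}
 g(\partial_{x_i},\partial_{x_j})=\delta_{ij}+O(|x|^2+|y|),\qquad g(\partial_{x_i},\partial_{y_a})=O(|y|).
\end{equation}
Divide the coordinates by $\eps$ and the metric by $t$. Identify the opposite sides $x_i=\pm L$ of the region $|x_i|\le L$, $|y|\le L$, obtaining
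\[
 Z=(\RR/2L\ZZ)^k\times\{y\in\Gamma:|y|\le L\}.
\]
The data $g,h,f$ become measurable data on $Z$. They differ by $O(r)$ from the data $g^0,h^0,f^0$ frozen at $p$, where $g^0$ is the product of $\sum dx_i^2$ with a piecewise flat metric on $\Gamma$.

The space $(Z,g^0)$ is a dilation by $L$ of a fixed pseudomanifold, whose metric varies with $p$ within fixed factors. The proof of \eqref{E:weyl} uses the metrics only up to equivalence. Hence $\Tr|e^{-\Delta}|^\theta\le C_\theta L^n$ for all measurable metrics on $Z$ close to $(g^0,h^0)$. The function $\beta_p$ is supported in $|x|\le L/4$, $|y|\le L/2$. By Lemma \ref{L:prop} we may compute $\mu(\beta_p)$ on $Z$, at time $1$, with an error $O(\eps^\infty)$.

List as $a_\nu$ the terms of degrees $1,\dots,k$ in the Taylor expansions of $g,h,f$ at $p$, treating each $n$-simplex separately. The degree $w_\nu$ of $a_\nu$ is called its weight; thus $\sup|a_\nu|=O(r^{w_\nu})$. Let $\iota_i(\nu)$ be the total number of factors $x_i$ and $dx_i$ in $a_\nu$. By \eqref{E:normal} there are no terms of the form $x_i\,dx_jdx_{j'}$. Therefore
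\begin{equation}\label{E:count}
 \sum_i\iota_i(\nu)\le2w_\nu,\quad\text{with strict inequality for the terms of }h.
\end{equation}
For real numbers $z_\nu\in[-1,1]$, add the terms $z_\nu a_\nu$ to the frozen data. Denote the result by $g(z),h(z),f(z)$, and put
\[
 A(z)=\beta_pf(z)\,e^{-\Delta_{g(z),h(z)}},\qquad\Phi(z)=\Str A(z).
\]
Let $z'$ have all its coordinates equal to $1$. Let $z''$ be obtained from $z'$ by setting to zero the coordinates which belong to $h$. The Taylor remainders are $O(r^{k+1})$, so Lemma \ref{L:smooth} and \eqref{E:interp} give
\begin{equation}\label{E:diff}
 \mu(\beta_p)=\Phi(z')-\Phi(z'')+O(\omega).
\end{equation}

\emph{Step 3: cancellation.} For each $i\le k$ the function $\Phi$ has the following two properties.
\begin{enumerate}
\item[(i)] It is invariant under $z_\nu\mapsto(-1)^{\iota_i(\nu)}z_\nu$. Indeed, this substitution is induced by the reflection $x_i\mapsto-x_i$ of $Z$, which preserves $\beta_p$.
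\item[(ii)] It vanishes if $z_\nu=0$ for all $\nu$ with $\iota_i(\nu)>0$. Indeed, the $i$-th circle is then a Riemannian factor of $Z$, and $h(z)$ is independent of $x_i$. The odd involution $dx_i\wedge{}+(dx_i\wedge{})^*$ anticommutes with $D$, and so commutes with $A(z)$.
\end{enumerate}
Let $\sum_JA_Jz^J$ be the Lagrange interpolation polynomial of $A$ on the grid of points of the cube with coordinates in $(k+1)^{-1}\ZZ$. The grid is symmetric and contains $0$, $z'$ and $z''$. So the polynomial $\sum_J(\Str A_J)z^J$ also has properties (i) and (ii). Thus $\Str A_J=0$ unless $\sum_\nu J_\nu\iota_i(\nu)$ is even and positive for every $i$. If this is so, and if $z^J$ involves a coordinate belonging to $h$, then \eqref{E:count} shows that the weight $\sum J_\nu w_\nu$ of $z^J$ exceeds $k$. Only such monomials contribute to $\Phi(z')-\Phi(z'')$.

By Lemma \ref{L:smooth} and Taylor's formula, $A(z)$ differs by $O(r^{k+1})$ in norm from a polynomial whose monomials have weight at most $k$. Interpolation reproduces that polynomial. Hence $\|A_J\|=O(r^{k+1})$ whenever $z^J$ has weight greater than $k$. Each $A_J$ is a fixed linear combination of values of $A$, so $\Tr|A_J|^\theta=O(L^n)$. By \eqref{E:interp}, $\Str A_J=O(\omega)$ for these $J$. Together with \eqref{E:diff}, this proves \eqref{E:bump}.
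\end{proof}

\section{The Cheeger--M\"uller type theorem}\label{S:main}

In this section we combine Theorem \ref{T:local} with Proposition \ref{P:index}, and then show that condition (R) cannot be omitted.

\subsection{The setting}
Let $(X,g)$ be a Riemannian pseudomanifold and let $(\E,h)$ be a flat Hilbertian bundle over $X$ with a Hermitian metric. The complexified determinant lines of the fibers form a flat Hermitian line bundle $\det\E$. If $h$ is represented by a positive operator in a parallel trivialization of $\E$, then the metric of $\det\E$ is represented by the function $\Det h$. The metric $h$ is \emph{unimodular} if this function is locally constant. In that case $\det\E$ is the trivial flat Hermitian line bundle $\CC$, because its holonomy is both positive and unitary.

\begin{Thm}\label{T:main}
(a) If $h$ is parallel, then for every Riemannian metric $g$
\[
 \R_t(X,\E)=\dim\E\cdot\R_t(X,\CC)+O(t^\infty).
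\]

(b) If (R) holds, in particular if $g$ and $h$ are piecewise smooth, then for every $\alpha<1/2$
\[
 \R_t(X,\E)=\R_t(X,\det\E)+(\dim\E-1)\,\R_t(X,\CC)+O(t^\alpha).
\]
\end{Thm}

\begin{proof}
By Theorem \ref{T:local}, applied to $\E$, $\det\E$ and $\CC$, we may assume that $X$ is a star. Then $\E=X\times M$.

If $h$ is parallel, all the operators in \eqref{E:cone} are the scalar ones tensored with $1_M$. So $\R_t(X,\E)=\dim M\cdot\R_t(X,\CC)$, which proves (a).

For (b), fix a scalar product on $M$, regard $h$ as a function with values in positive operators, and put $h_s=1+s(h-1)$. Then $\int_0^1\Tr_M(h_s^{-1}\dot h_s)\,ds=\log\Det h$. Apply Corollary \ref{C:anomaly} and Proposition \ref{P:index} to the analytic torsion, and \eqref{E:iso} to the combinatorial torsion. We find
\begin{multline*}
 \R_t(X,\E)-\dim\E\cdot\R_t(X,\CC)=-\tfrac12\Str\big((\log\Det h)\,e^{-t\Delta}\big)\\
 +\tfrac12\sum_\sigma(-1)^{\dim\sigma}\chi(\sfH_\sigma)\log\Det h(b_\sigma)+O(t^\alpha).
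\end{multline*}
The two terms on the right depend only on $\Det h$. The same formula for $\det\E$ shows that their sum is $\R_t(X,\det\E)-\R_t(X,\CC)+O(t^\alpha)$.
\end{proof}

Subtracting the formulas for two bundles, we obtain an equality with no correction term.

\begin{Cor}\label{C:ratio}
Let $\E$ and $\E'$ be flat Hilbertian bundles of the same dimension, possibly over different von Neumann algebras. Suppose that the metric of each is either parallel, or unimodular and subject to (R). Then
\[
 \lim_{t\to0}\rho_t(X,\E)\otimes\rho_t(X,\E')^{-1}=\rho_K(X,\E)\otimes\rho_K(X,\E')^{-1}
\]
in $\det\calH(X,\E)\otimes(\det\calH(X,\E'))^*$. In particular, the limit exists and does not depend on $g$.
\end{Cor}

\begin{Cor}\label{C:smooth}
Let $X$ be a smooth compact manifold of any dimension, possibly with boundary, and let $K$ be a smooth triangulation. Let $\E$ be any flat Hilbertian bundle and let $g,h$ be any smooth metrics. Then the $\zeta$-regularized torsion $\rho^{\rm an}(X,\E)$ with absolute boundary conditions is defined, and $\R=\log(\rho^{\rm an}/\rho_K)$ satisfies
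\begin{equation}\label{E:smooth}
 \R(X,\E)=\R(X,\det\E)+(\dim\E-1)\,\R(X,\CC).
\end{equation}
If $h$ is unimodular and $g$ is a product near the boundary, then
\begin{equation}\label{E:two}
 \rho^{\rm an}(X,\E)=2^{\,\dim\E\cdot\chi(\partial X)/4}\,\rho_K(X,\E).
\end{equation}
\end{Cor}

\begin{proof}
The classical heat expansion gives \eqref{E:expansion} for the line bundles $\det\E$ and $\CC$. By Theorem \ref{T:main}(b) it then holds for $\E$. Now use \ref{SS:zeta} and compare constant terms. For a metric which is a product near the boundary, the scalar Cheeger--M\"uller theorem states that $\R(X,\CC)=\frac14\chi(\partial X)\log2$; see \cite{Ch79,Mu78,Lu,BM}. This gives \eqref{E:two}.
\end{proof}

For closed $X$ of odd dimension, \eqref{E:two} is the Cheeger--M\"uller type theorem of \cite{BCFM}. For general $g$ and $h$, the right hand side of \eqref{E:smooth} involves only bundles of rank one, which are covered by \cite{BZ,BM}.

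\begin{Prop}\label{P:sharp}
Let $X=S^1\times T^2$, where $S^1=\RR/\ZZ$ has coordinate $x$. Let $\E$ be the trivial Hermitian bundle $\CC^2$ with the flat connection $d+\operatorname{diag}(1,-1)\,dx$; its metric is smooth and unimodular. There is a Riemannian metric $g$ on $X$, smooth outside a circle, for which $\R_t(X,\E)-2\R_t(X,\CC)$ has no finite limit as $t\to0$.
\end{Prop}

\begin{proof}
Put $\Theta_g(u)=\Str(Ne^{-u\Delta_\E})-2\Str(Ne^{-u\Delta})$. The values of $\R_t(X,\E)-2\R_t(X,\CC)$ at $t$ and $2t$ differ by $J_g(t)=\frac12\int_t^{2t}\Theta_g(u)\,du/u$. We use metrics $g=f^2dx^2+g'$, where $f$ is a function and $g'$ is a metric on $T^2$. Call $(f,g')$ standard where $f=1$ and $g'$ is the Euclidean metric.

Fix a flat cylinder and a function on it which equals $1$ near one end and $2$ near the other. Choose two smooth patterns $(f,g')$ on the unit square, both standard near its boundary. Each is to contain two copies of the cylinder with its function, and $f$ is to be locally constant outside them. The part outside the cylinders where $f=2$ consists of two discs in the first pattern, and of one annulus in the second.

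Let $g$ be smooth, and standard over a square $O$. Fill half of $O$ with $\nu\asymp\eps^{-2}$ copies of one of the patterns, scaled by $\eps$. This gives two metrics $g_1,g_2$, which over $O$ lie within a fixed factor of the standard metric. Let $\eps^3\le u\le2\eps^3$. By Lemma \ref{L:prop}, the contributions to $\Theta_{g_1}(u)-\Theta_{g_2}(u)$ of the cylinders, and of the complement of the small squares, cancel up to $O(\eps^\infty)$.

Over each remaining piece, $f$ is a constant $\ell$ and the metric is a product. The contribution of the piece to $\Theta$ is, up to $O(\eps^\infty)$, the product of
\[
 q_\ell(u)=2\ell(4\pi u)^{-1/2}\big(1-e^{-u/\ell^2}\big)\sim\ell^{-1}\sqrt{u/\pi}
\]
with the integral over the piece of the local supertrace of the heat kernel of $g'$. The latter supertrace is negligible where $g'$ is flat. We may therefore close the small square up to a torus, double the piece along its cylindrical ends, and apply the McKean--Singer formula. The integral is the Euler characteristic of the piece in that torus. For $\ell=1,2$ the totals are $-2,2$ in the first pattern and $0,0$ in the second. Hence
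\[
 \Theta_{g_1}(u)-\Theta_{g_2}(u)=2\nu\big(q_2(u)-q_1(u)\big)+O(\eps^\infty)\asymp-\eps^{-1/2}.
\]
So for small $\eps$ one of the two metrics has $|J(\eps^3)|>2$.

For fixed $t$, the number $J_g(t)$ is continuous under convergence in measure of metrics lying within a fixed factor of each other. Indeed, the partial inverse of $d$ is given by \eqref{E:S}, with the last projection replaced by the projection onto the image of the differential. It is the product of a fixed compact operator with self-adjoint factors which converge strongly, so it converges in norm. Thus the nonzero eigenvalues converge, the Betti numbers are constant, and \eqref{E:weyl} gives dominated convergence.

We can therefore choose a square $O'$ in the unused half of $O$, so small that $|J(\eps^3)|>1$ persists under all further changes over $O'$ within the fixed factor. Start from the standard metric and repeat this construction, with squares shrinking to a point and with $\eps\to0$. The limiting metric has $|J_g(t_j)|>1$ along a sequence $t_j\to0$.
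\end{proof}

\end{document}
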